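# A linear lower bound on the depth of quantum approximate optimization for every $p$-spin model with $p\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum approximate optimization algorithm (QAOA) finds the optimum of any cost function when its depth tends to infinity, but little is known about the depth it needs on dense random instances. For the Ising $p$-spin model, existing obstructions concern even $p$ and stop at or below logarithmic depth. We prove that for every $p\ge3$, approximating the ground state energy of $n$ spins to a fixed accuracy requires depth $\Omega(n)$. Below that depth, the success probability is exponentially small. The bound holds for every quantum algorithm that accesses the Hamiltonian through phase queries, with arbitrary angles, mixers and ancillas. Bounded depth is known to suffice for $p=2$, so the range of $p$ is best possible. The proof combines a decomposition of the Gaussian disorder that tracks queries made in superposition with a reduction from optimization to the search for a hidden spike.

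## 1 Introduction

Random optimization problems are a standard testing ground for quantum heuristics. Most rigorous limitations on these heuristics use locality or stability: a shallow circuit reacts weakly to a small change of the instance, and so cannot cross gaps in the set of good solutions. These arguments give nothing once the depth exceeds a constant multiple of $\log n$. This paper develops an argument that uses neither property.

### 1.1 The Ising $p$-spin model

Let $\Sigma=\{\pm n^{-1/2}\}^n$, let $\mathbb T=(\mathbb R^n)^{\otimes p}$, and write $v_x=x^{\otimes p}$. For $G\in\mathbb T$, define the energy per spin and its maximum by
$$h_G(x)=\frac{\langle G,v_x\rangle}{\sqrt n},\qquad M(G)=\max_{x\in\Sigma}h_G(x).$$
The $p$-spin Hamiltonian is $H=nh_G$, where $G$ is *standard*, meaning that its entries are i.i.d. $\mathcal N(0,1)$. The task is to find $x$ with $h_G(x)\ge M(G)-\varepsilon$.

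### 1.2 The QAOA and quantum query algorithms

The depth-$k$ QAOA (Farhi, Goldstone and Gutmann, 2014) measures the state
$$e^{-i\beta_k\mathsf X}e^{-i\gamma_kH}\cdots e^{-i\beta_1\mathsf X}e^{-i\gamma_1H}|+\rangle^{\otimes n}\tag{1}$$
in the computational basis. Here $\mathsf X$ is the sum of the $n$ Pauli $X$ operators.

We work with a much larger class. The *rank* of $b\in\mathbb T$ is the least dimension of a subspace $S\subseteq\mathbb R^n$ with $b\in S^{\otimes p}$.

**Definition 1.** A *$k$-query algorithm* starts from a unit vector $\psi_0$ in a finite-dimensional Hilbert space $\mathcal H$ and computes
$$\psi_t=U_t\Big(\sum_{b\in\mathcal B_t}e^{i\langle b,G\rangle}\Pi_{t,b}\Big)\psi_{t-1},\qquad t=1,\dots,k.$$
The $U_t$ are unitary, and the $\Pi_{t,b}$ are orthogonal projections with $\sum_b\Pi_{t,b}=I$. Each $\mathcal B_t\subset\mathbb T$ consists of at most $2^{pn}$ tensors of rank at most two. The output $\hat x\in\Sigma$ results from a projective measurement of $\psi_k$. None of these objects depends on $G$.

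The QAOA has $\mathcal B_t=\{-\gamma_t\sqrt n\,v_x:x\in\Sigma\}$. Rank two also allows coherent queries to directional derivatives of $H$. Neither the norms of the query tensors nor the complexity of the unitaries is restricted.

### 1.3 From logarithmic depth to linear depth

**Known obstructions.** Farhi, Gamarnik and Gutmann (2020) used the overlap gap property to rule out the QAOA at small logarithmic depth for independent sets in sparse random graphs. Chou et al. (2022) and Chen, Huang and Marwaha (2023) extended this to sparse constraint satisfaction problems. The stability method of Anschuetz (2025) also stops at logarithmic depth.

For the dense model, Basso, Gamarnik, Mei and Zhou (2022) proved that the QAOA of any constant depth stays a fixed distance below the optimum when $p\ge4$ is even; see also Goh (2024) on logarithmic depth. Anshu and Metger (2023) reached depth $o(\log\log n)$ under a strengthened overlap gap assumption. For $p=2$ the situation is different: every fixed accuracy is attained in expectation at a depth independent of $n$ (OpenAI, 2026).

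**What happens at larger depth?** Basso et al. observed that no known limitation applies beyond depth of about $2\log n$. They left open how quickly the depth must grow to give arbitrarily good approximations. In particular:

> *Can the QAOA approximate the $p$-spin ground state to any accuracy at polylogarithmic depth, or at any depth $o(n)$?*

### 1.4 An overview of the contributions

We answer this question in the negative for every $p\ge3$, odd or even.

- **A query lower bound.** Every algorithm with at most $cn$ queries misses the optimum by a constant, except with exponentially small probability (Theorem 1).
- **A general tool.** A hidden spike whose possible directions are nearly orthogonal has little effect on such an algorithm, however large its angles are (Theorem 2).
- **A description of the landscape.** We prove the required clustering and chaos estimates for all $p\ge3$ without the Parisi formula (Propositions 1 and 2).

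### 1.5 Notation

Unless other dependencies are indicated, $c$ and $C$ are positive constants that depend only on $p$. We always take $n$ large in terms of all constants. The pairing $\langle\cdot,\cdot\rangle$ of tensors is bilinear, also over $\mathbb C$. Relative entropy is denoted by $\mathrm{KL}$.

Put $e_n=\mathbb E M(G)$. Sudakov's inequality and the union bound give $c\le e_n\le1.2$. The near-optimal sets are
$$S_\Delta(G)=\{x\in\Sigma:h_G(x)\ge e_n-\Delta\}.$$

## 2 Main results

### 2.1 A lower bound for all query algorithms

**Theorem 1.** *For every $p\ge3$ there are $\varepsilon,c>0$ such that, for all large $n$, every algorithm with $k\le cn$ queries satisfies*
$$\mathbb P\big(h_G(\hat x)\ge M(G)-\varepsilon\big)\le e^{-cn}.$$

The probability is over both $G$ and the measurement. The proof is in Appendix B.1.

### 2.2 Consequences for the QAOA

Theorem 1 applies directly to (1) with any real angles chosen independently of $G$. In practice the angles are tuned to the instance. Allowing this costs only a logarithmic factor.

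**Corollary 1.** *Let $p\ge3$ and let $\varepsilon$ be as in Theorem 1. Let $s_G(\gamma,\beta)$ be the probability that measuring (1) returns $x$ with $h_G(x)\ge M(G)-\varepsilon$. There is $c>0$ such that, for $k\le cn/\log n$,*
$$\mathbb E\sup_{\gamma,\beta\in[-n^{10},n^{10}]^k}s_G(\gamma,\beta)\le e^{-cn}.$$

**Remark 1.** Together with OpenAI (2026), Theorem 1 gives a dichotomy. For $p=2$, each accuracy is reached at bounded depth. For every $p\ge3$, some fixed accuracy needs linear depth.

**Remark 2.** We do not identify the best $\varepsilon$, and we do not claim that linear depth suffices. A query argument cannot give a superpolynomial bound, because polynomially many queries determine $H$ to high accuracy.

## 3 The two technical ingredients

### 3.1 Quantum queries cannot find a spread spike

Let $\pi$ be a measure of total mass at most one on a finite set of labels. Each label $\ell$ comes with a target set $E_\ell\subseteq\Sigma$ and a spike
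$$V_\ell=\sum_{j=1}^J a_{\ell j}\,v_{x_{\ell j}},\qquad x_{\ell j}\in\Sigma,\quad a_{\ell j}\in[-1/J,1/J].$$
We call $\pi$ *$(\alpha,\zeta)$-spread* if, for every $y\in\Sigma$ and every $j$,
$$\pi\{\ell:y\in E_\ell\}\le\alpha,\qquad \pi\{\ell:a_{\ell j}\ne0,\ |\langle x_{\ell j},y\rangle|\ge\zeta\}\le\alpha .\tag{2}$$
Let $\mathbb P_\ell$ denote the law of the output on the input $G+\lambda\sqrt n\,V_\ell$, with $G$ standard.

**Theorem 2.** *Let $1\le k\le n/10$, $\lambda,\zeta\in(0,1]$ and $\alpha\in[e^{-n},1]$, and let $\pi$ be $(\alpha,\zeta)$-spread. For every $k$-query algorithm and every integer $1\le m\le\lambda n$,*
$$\sum_\ell\pi(\ell)\,\mathbb P_\ell(\hat x\in E_\ell)\le Cn^4\Big(\frac{C\lambda n}{m}\Big)^{2m}\bigg[\sqrt\alpha+\binom{pm+10k}{10k}^{J}\big(J\alpha+\zeta^{pm}\big)\bigg].$$

**Relation to earlier methods.** For a classical algorithm, one conditions on the disorder along the span of the queries, and the remainder stays Gaussian (Bolthausen, 2014; Bayati and Montanari, 2011). Simchowitz, El Alaoui and Recht (2018) used such conditioning for query lower bounds in spiked models.

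Queries in superposition have no definite span. We split the disorder into two halves and read an approximate span from the Fourier transform of one half. After a phase correction, the state is a slowly varying function of the other half.

Recording queries in the Fourier domain is due to Zhandry (2019). The rank of Fourier frequencies was used for matrix problems by Augustino et al. (2026) and Childs (2026). We also use the hybrid argument of Bennett et al. (1997), penalized least squares (Birgé and Massart, 2001), and a truncation in the spirit of the low-degree method (Kunisky, Wein and Bandeira, 2019).

### 3.2 The landscape near the ground state

For $T\subseteq\Sigma$, let $\mathcal W(T)=\mathbb E\max_{x\in T}h_{G'}(x)$ with $G'$ an independent standard tensor, and put $\mathcal W(\emptyset)=0$. Call $G$ *$\delta$-regular* if
$$M(G)\le e_n+\delta\qquad\text{and}\qquad \mathcal W(S_\Delta(G))\le5\sqrt\Delta\quad\text{for all }\Delta\ge\delta .$$
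Balls in $\Sigma$ are taken with respect to the distance $\min_\pm\|x\pm y\|$.

**Lemma 1.** *For $\delta\in(0,1)$, a standard tensor is $\delta$-regular with probability at least $1-e^{-c(\delta)n}$. If $G$ is $\delta$-regular, then:*

1. *for $\Delta\ge\delta$ and $r\in(0,1)$, the set $S_\Delta(G)$ is covered by $e^{C\Delta n/r^2}$ balls of radius $r$;*
2. *$|S_\delta(G)|\le e^{\sigma(\delta)n}$, where $\sigma(\delta)\to0$ as $\delta\to0$.*

The next statement is where $p\ge3$ enters the geometry.

**Proposition 1 (clustering).** *There is $\omega_0\in(0,1/2)$ such that, for each $\zeta\in(0,\omega_0]$, there are an integer $K$ and $\kappa>0$ with the following property. Let $G^1,\dots,G^K$ be jointly Gaussian standard tensors with common entrywise correlation $\rho\in[0,1]$. With probability at least $1-e^{-\kappa n}$, whenever $z\in\Sigma$ and*
$$x^a\in S_{\zeta^{5/2}}(G^a),\qquad|\langle x^a,z\rangle|\ge\zeta\qquad(a=1,\dots,K),$$
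*there are $a\ne b$ with $|\langle x^a,x^b\rangle|\ge\omega_0$.*

Call $x$ and $y$ *adjacent*, written $x\sim y$, if $|\langle x,y\rangle|\ge\omega_0$. Every point is adjacent to itself. Let $(G_s)_{0\le s\le1}$ be a standard Brownian motion in $\mathbb T$, and put $G=G_1$.

**Proposition 2 (chaos at a linear rate).** *There is $c_0\in(0,1)$ such that, for every $t_*\in(0,1/2]$, there is $\delta>0$ for which*
$$\chi_t:=\max_{z\in\Sigma}\mathbb P\big(G\text{ is }\delta\text{-regular and }x\sim z\text{ for some }x\in S_\delta(G)\ \big|\ G_{1-t}\big)$$
*satisfies $\mathbb E\chi_t\le e^{-4c_0tn}$ for all $t\in[t_*,1/2]$.*

These three statements are proved in Appendix C. For even $p$, overlap gaps were established by Chen, Gamarnik, Panchenko and Rahman (2019). Our proof of Proposition 1 gains concentration by averaging over weakly correlated points, as in Subag (2018) and Huang and Sellke (2023). Earlier results on disorder chaos include Chatterjee (2009) and Eldan (2020).

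**How the ingredients fit together.** We give the algorithm all of the disorder except a small final increment. By Proposition 2, it is then still unknown where the near-optimal points will lie. We attach to the algorithm's output a coarse label, conditionally on which the final increment is close in relative entropy to a Gaussian plus a spread spike. Theorem 2 forbids recovering such a label.

## 4 Discussion

The logarithmic barrier in earlier work is a limitation of the methods: for $p\ge3$, the QAOA remains suboptimal up to linear depth. Several questions remain.

- For classical Lipschitz algorithms and even $p$, the exact energy threshold is known (Huang and Sellke, 2022). Does the same threshold bind quantum query algorithms? Our argument applies only near the ground state.
- The restriction $k\le cn$ comes from the dimension count in Lemma 4. What is the true query complexity for $p=3$?
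- Our proof relies on Gaussian disorder. It does not cover sparse random instances.

---

# Appendix

## A Proof of Theorem 2

Rescale the query tensors so that the unspiked input is $X+Y$, with $X,Y$ independent and standard. The spike then shifts $X$ by $\tau V_\ell$, where $\tau=\lambda\sqrt{2n}$.

Expanding over paths $\mathbf b=(b_1,\dots,b_t)$, the state on input $Z$ is
$$\psi_t(Z)=\sum_{\mathbf b}c_{\mathbf b}\,e^{i\langle B_{\mathbf b},Z\rangle},\qquad B_{\mathbf b}=b_1+\dots+b_t,\quad\|c_{\mathbf b}\|\le1 .$$
There are at most $2^{pnk}$ paths.

Let $\mathsf S_d$ be the projection of $(\mathbb C^n)^{\otimes d}$ onto symmetric tensors, and let $D_r(d)=\binom{d+r-1}{r-1}$. We use the standard identity (Harrow, 2013)
$$\mathsf S_d=D_r(d)\,\mathbb E\,(ww^*)^{\otimes d}\quad\text{on }(\mathbb C^r)^{\otimes d},\tag{3}$$
where $w$ is uniform on the unit sphere of $\mathbb C^r$.

### A.1 Recording the queries

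Let $\phi(W)\propto e^{-\|W\|^2}$, normalized so that $\phi^2$ is the density of $\mathcal N(0,I/4)$ on $\mathbb T$. Define
$$\Psi_t(X,P)=\sum_{\mathbf b}c_{\mathbf b}\,e^{i\langle B_{\mathbf b},X\rangle}\phi(P-B_{\mathbf b}).$$
We have $\int\phi(P-B)\phi(P-B')\,dP=e^{-\|B-B'\|^2/2}=\mathbb Ee^{i\langle B-B',Y\rangle}$. Hence, for every operator $A$ on $\mathcal H$ and every real $X$,
$$\int\|A\Psi_t(X,P)\|^2\,dP=\mathbb E_Y\|A\psi_t(X+Y)\|^2.\tag{4}$$
Norms of functions of $(X,P)$ are $L^2$ norms, for Gaussian measure in $X$ and Lebesgue measure in $P$.

By Carathéodory's theorem, when $r=n$ and $d=pn$ the average in (3) equals a weighted average over a set $\Omega$ of at most $D_n(pn)^2+1$ unit vectors. Define the *dictionary*
$$\mathcal D=\bigcup_t\mathcal B_t\ \cup\ \{v_x:x\in\Sigma\}\ \cup\ \{\operatorname{Re}w^{\otimes p},\operatorname{Im}w^{\otimes p}:w\in\Omega\}.$$
Its elements have rank at most two. Since $D_n(pn)\le2^{(p+1)n}$, we have $|\mathcal D|\le e^{3pn}$.

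Put $\Lambda=20pn$, and let $\operatorname{pr}_D$ be the projection onto the span of $D\subseteq\mathcal D$. Let $D(P)$ minimize
$$\|P-\operatorname{pr}_DP\|^2+\Lambda|D|,$$
with ties broken by a fixed order. Set $\hat B(P)=\operatorname{pr}_{D(P)}P$ and $Q(P)=P-\hat B(P)$. Finally, let $\mathcal V$ consist of the $V_\ell$ and the $w^{\otimes p}$ with $w\in\Omega$. All these tensors have norm at most one.

**Lemma 2.** *For all $P$ and all $V\in\mathcal V$, we have $|\langle Q(P),V\rangle|\le\sqrt\Lambda$. If $B$ lies in the span of $s\ge0$ dictionary elements and $W\sim\mathcal N(0,I/4)$, then*
$$\mathbb P\big(|D(B+W)|>2s\big)\le2e^{-6pn(2s+1)}.$$

*Proof.* Adding a nonzero $d\in\mathcal D$ to $D(P)$ lowers the squared residual by at least $\langle Q,d\rangle^2/\|d\|^2$. Hence $\langle Q,d\rangle^2\le\Lambda\|d\|^2$, which gives the first claim.

Let $D_0$ be the given $s$ elements, and suppose that $D=D(B+W)$ has size $j>2s$. Comparing $D$ with $D_0$ gives
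$$\|W\|^2-\|\operatorname{pr}_{D\cup D_0}W\|^2+\Lambda j\le\|W\|^2+\Lambda s .$$
So $\|\operatorname{pr}_{D\cup D_0}W\|^2\ge\Lambda j/2$. For fixed $D$, we have $\mathbb E\exp\|\operatorname{pr}_{D\cup D_0}W\|^2\le2^j$. The probability of size $j$ is therefore at most $(2e^{3pn-\Lambda/2})^j\le e^{-6pnj}$. Sum over $j>2s$. ∎

Define the corrected state
$$f_t(X,P)=e^{-i\langle\hat B(P),X\rangle}\Psi_t(X,P).$$
To interpolate across query $t$, put, for $z\in[0,1]$,
$$g_{t,z}=\sum_{b\in\mathcal B_t}e^{i\langle Q_{b,z}(P)-P,\,X\rangle}\,\Pi_{t,b}U_t^{-1}\Psi_t,\qquad Q_{b,z}(P)=(1-z)Q(P-b)+zQ(P).$$
The definitions give
$$g_{t,1}=U_t^{-1}f_t,\qquad g_{t,0}(X,P)=\sum_b\Pi_{t,b}f_{t-1}(X,P-b).\tag{5}$$
Both maps in (5) are isometries that do not involve $X$. Below, $\partial_V$ is the derivative in $X$ along $V$.

### A.2 Bounding the derivatives

**Lemma 3.** *For $V\in\mathcal V$ and $0\le j\le n$, we have $\|\partial_V^jg_{t,z}\|\le(3\sqrt\Lambda)^j$.*

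*Proof.* For $\xi\in\mathbb C$, write $\xi V=A_1+iA_2$ with $A_1,A_2$ real. The identity $e^{\langle W,A_2\rangle}\phi(W)=e^{\|A_2\|^2/4}\phi(W-A_2/2)$ gives the pointwise formula
$$\|\Pi_{t,b}g_{t,z}(X+\xi V,P)\|=e^{-\langle Q_{b,z}(P),A_2\rangle+\|A_2\|^2/4}\,\|\Pi_{t,b}U_t^{-1}\Psi_t(X+A_1,P-A_2/2)\|.\tag{6}$$
The state $\psi_t$ has norm one on every real input. So (4) and Lemma 2 yield
$$\|g_{t,z}(\cdot+\xi V)\|\le e^{|\xi|\sqrt\Lambda+|\xi|^2/4}.$$
This proves the case $j=0$. For $j\ge1$, apply Cauchy's estimate on the circle $|\xi|=j/\sqrt\Lambda$, using $j!\le j^j$ and $j\le\Lambda/20$. ∎

Lemma 3 bounds each direction separately. To bound many directions together, we use the rank.

For $\mathbf m=(m_1,\dots,m_J)$ with sum $m$ and a function $f$ of $X$, regard $\nabla^mf$ as a tensor with $pm$ indices. Set
$$s_{\mathbf m}(f)=\|(\mathsf S_{pm_1}\otimes\cdots\otimes\mathsf S_{pm_J})\nabla^mf\|^2,\qquad s_*(f)=\|\mathsf S_{pn}\nabla^nf\|^2,$$
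where the norms are Gaussian $L^2$ norms.

**Lemma 4.** *Let $f(X)=\sum_Bc_Be^{i\langle B,X\rangle}$ be a finite sum in which each $B$ has rank at most $r\le n$. For $1\le m\le n$ and $L\ge3n$,*
$$s_{\mathbf m}(f)\le D_r(pm)^JL^m\big(2\|f\|^2+(2/L)^ns_*(f)\big).$$

The frequencies need not lie in a common $r$-dimensional subspace.

*Proof.* It suffices to treat scalar $f$. The Segal–Bargmann transform sends $e^{i\langle B,X\rangle}$ to $e^{-\|B\|^2/2}e^{i\langle B,Z\rangle}$. It commutes with derivatives, and it is an isometry onto the entire functions that are square integrable for the standard complex Gaussian measure $\mu$.

Homogeneous components are orthogonal for all three quadratic forms in the lemma. We may therefore assume that $f$ lies in the space $\mathcal F$ of homogeneous polynomials of some degree $N$, and is a combination of powers $\langle B,Z\rangle^N$ with $B$ of rank at most $r$.

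*Step 1: reduction to $r$ coordinates.* The group $U(n)$ acts unitarily on $\mathcal F$ and preserves the three forms. Write the isotypic decomposition as $\mathcal F=\bigoplus_\nu A_\nu\otimes K_\nu$, with $A_\nu$ irreducible.

Let $\mathcal F_r$ consist of the polynomials that involve only entries of $Z$ with all indices at most $r$. This is the fixed space of the subgroup $\{I_r\oplus e^{i\vartheta}I_{n-r}\}$. Hence $\mathcal F_r=\bigoplus_\nu A^0_\nu\otimes K_\nu$, where $A_\nu^0$ is the fixed space in $A_\nu$.

Each power $\langle B,Z\rangle^N$ is a rotation of an element of $\mathcal F_r$. So $f$ has components only where $A^0_\nu\neq0$. Write $f=\sum_{\nu,j}e_{\nu j}\otimes u_{\nu j}$, with $(e_{\nu j})_j$ orthonormal in $A_\nu$. Choose unit vectors $e^0_\nu\in A_\nu^0$.

By Schur's lemma, every invariant Hermitian form $s$ satisfies
$$s(f)=\sum_{\nu,j}s(e^0_\nu\otimes u_{\nu j}).$$
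It is thus enough to prove the inequality for $f\in\mathcal F_r$.

*Step 2: comparison of moments.* Let $f\in\mathcal F_r$. Let $V_j=w_j^{\otimes p}$, with the $w_j$ independent and uniform on the unit sphere of $\mathbb C^r$. By (3),
$$s_{\mathbf m}(f)\le D_r(pm)^J\,\mathbb E\Big\|\prod_j\partial_{V_j}^{m_j}f\Big\|^2.$$
The function $\prod_j\partial_{V_j}^{m_j}f$ is the orthogonal projection of $\prod_j\langle\bar Z,V_j\rangle^{m_j}f$ onto entire functions. The weighted arithmetic–geometric mean inequality therefore gives
$$\mathbb E\Big\|\prod_j\partial_{V_j}^{m_j}f\Big\|^2\le\mathbb E\int|\langle\bar Z,V_1\rangle|^{2m}|f|^2d\mu\le L^m\Big(\|f\|^2+L^{-n}\,\mathbb E\int|\langle\bar Z,V_1\rangle|^{2n}|f|^2d\mu\Big).$$

Expand $f$ in powers of the coordinate along $V_1$. On the component of degree $a$, the last integral multiplies the squared norm by the falling factorial $(a+n)_n$. The operator $\partial_{V_1}^n$ multiplies it by $(a)_n$. Considering $a\le2n$ and $a>2n$ separately gives
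$$(a+n)_n\le(3n)^n+2^n(a)_n .$$
Finally, $\mathbb E\|\partial_{V_1}^nf\|^2=s_*(f)/D_r(pn)\le s_*(f)$. ∎

**Lemma 5.** *With $L=18e(p+1)\Lambda$,*
$$\sum_\ell\pi(\ell)\|\partial_{V_\ell}^mg_{t,z}\|^2\le\Gamma^2:=4\,D_{10k}(pm)^JL^m(J\alpha+\zeta^{pm}).$$

*Proof.* Call $(b,P)$ *good* if both $|D(P)|$ and $|D(P-b)|$ are at most $2k$. Split $g_{t,z}=g^{\rm good}+g^{\rm bad}$ accordingly. The two parts and their derivatives are orthogonal.

*The good part.* For good $(b,P)$, the frequencies of $\Pi_{t,b}g_{t,z}(\cdot,P)$ are
$$B_{\mathbf b}-(1-z)\big(b+\hat B(P-b)\big)-z\hat B(P),\qquad b_t=b.$$
Each lies in the span of $5k$ dictionary elements, and so has rank at most $10k$. By Lemma 3 and the choice of $\Omega$, the sum of $s_*$ over $b$, integrated over $P$, is at most
$$D_n(pn)(9\Lambda)^n\le(9e(p+1)\Lambda)^n=(L/2)^n.$$
Applying Lemma 4 to each good $(b,P)$ gives $s_{\mathbf m}(g^{\rm good})\le3D_{10k}(pm)^JL^m$.

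By Jensen's inequality, $\|\partial_{V_\ell}^mg^{\rm good}\|^2$ is at most a multinomial average over $\mathbf m$ of
$$\|\langle\nabla^mg^{\rm good},T_\ell\rangle\|^2,\qquad T_\ell=\bigotimes_jx_{\ell j}^{\otimes pm_j}.$$
Here $T_\ell$ is replaced by zero if $a_{\ell j}=0$ for some $j$ with $m_j>0$.

The $T_\ell$ lie in the range of $\bigotimes_j\mathsf S_{pm_j}$. By the Schur test and (2),
$$\Big\|\sum_\ell\pi(\ell)T_\ell T_\ell^{\top}\Big\|_{\rm op}\le\max_\ell\sum_{\ell'}\pi(\ell')|\langle T_\ell,T_{\ell'}\rangle|\le J\alpha+\zeta^{pm}.$$
So the good part contributes at most $3\Gamma^2/4$.

*The bad part.* Treat each path separately, with $W=P-B_{\mathbf b}\sim\mathcal N(0,I/4)$. By Lemma 2, the bad event has probability at most $e^{-12pnk}$. Differentiation multiplies the path by $(i\langle Q_{b,z}-W,V_\ell\rangle)^m$, whose $L^4$ norm is at most $(\sqrt\Lambda+\sqrt m)^m$. The Hölder and triangle inequalities give
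$$\|\partial_{V_\ell}^mg^{\rm bad}\|\le2^{pnk}e^{-3pnk}(2\sqrt\Lambda)^m\le\sqrt\alpha\,L^{m/2}.$$
This contributes at most $\Gamma^2/4$. ∎

### A.3 A hybrid argument for the Taylor remainder

Define
$$\mathsf T_\ell g=\sum_{j\le m}\frac{\tau^j}{j!}\partial_{V_\ell}^jg,\qquad\mathsf R_\ell g=g(\cdot+\tau V_\ell)-\mathsf T_\ell g .$$
Write $\|(g_\ell)\|_\pi^2=\sum_\ell\pi(\ell)\|g_\ell\|^2$.

**Step 1: the remainder.** For fixed $(b,P)$, we have $g_{t,z}=e^{iz\langle A,X\rangle}g_{t,0}$ with $A=Q(P)-Q(P-b)$. Put $a=\langle A,V_\ell\rangle$, so that $|a|\le2\sqrt\Lambda$. Then
$$e^{-iz\langle A,X+\tau V_\ell\rangle}\,\mathsf R_\ell g_{t,z}=g_{t,0}(\cdot+\tau V_\ell)-e^{-iz\tau a}\sum_{j\le m}\frac{\tau^j}{j!}(\partial_{V_\ell}+iza)^jg_{t,0}.$$
The $z$-derivative of the right side telescopes. Its pointwise norm is $\tau|a|\,\tau^m\|\partial_{V_\ell}^mg_{t,z}\|/m!$. By (5) and Lemma 5,
$$\|(\mathsf R_\ell f_t)\|_\pi\le\|(\mathsf R_\ell f_{t-1})\|_\pi+2\tau\sqrt\Lambda\,\frac{\tau^m}{m!}\,\Gamma .\tag{7}$$

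Initially, $f_0=e^{-i\langle\hat B(P),X\rangle}\phi(P)\psi_0$. Its remainder is pointwise at most $|\tau\langle\hat B,V_\ell\rangle|^{m+1}\phi/(m+1)!$. By Lemma 2, $\hat B\ne0$ has probability at most $2e^{-6pn}$ under $\phi^2$. Also $|\langle\hat B,V_\ell\rangle|\le\sqrt\Lambda+|\langle P,V_\ell\rangle|$. Hölder's inequality gives
$$\|\mathsf R_\ell f_0\|\le\sqrt\alpha\,\frac{(2\tau\sqrt\Lambda)^{m+1}}{m!},$$
which is at most the last term of (7). Since $\tau\sqrt L\le C\lambda n$, we conclude that
$$\|(\mathsf R_\ell f_k)\|_\pi^2\le Cn^4\Big(\frac{C\lambda n}m\Big)^{2m}D_{10k}(pm)^J(J\alpha+\zeta^{pm}).\tag{8}$$

**Step 2: the Taylor polynomial.** Let $\mathsf M_\ell$ be the projection onto the outcome $\hat x\in E_\ell$. Let $p_\ell$ be the probability of this outcome without a spike. By (2), $\sum_\ell\pi(\ell)p_\ell\le\alpha$.

For real $\xi_1$, the Cauchy–Schwarz inequality applied to the Gaussian likelihood ratio gives
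$$\mathbb E\|\mathsf M_\ell\psi_k(X+Y+\xi_1V_\ell)\|^2\le e^{\xi_1^2/2}\sqrt{p_\ell}.$$
The computation in (6) applies also to $\mathsf M_\ell f_k$. Together with (4), it shows that for complex $\xi$,
$$\|(\mathsf M_\ell f_k(\cdot+\xi V_\ell))\|_\pi\le\alpha^{1/4}e^{|\xi|\sqrt\Lambda+|\xi|^2/4}.$$
We apply Cauchy's estimate as in Lemma 3. Since $m\le3\tau\sqrt\Lambda$, this yields
$$\|(\mathsf M_\ell\mathsf T_\ell f_k)\|_\pi\le\alpha^{1/4}\sum_{j\le m}\frac{(3\tau\sqrt\Lambda)^j}{j!}\le\alpha^{1/4}\Big(\frac{3e\tau\sqrt\Lambda}m\Big)^m.\tag{9}$$

By (4), the left side of Theorem 2 equals $\|(\mathsf M_\ell f_k(\cdot+\tau V_\ell))\|_\pi^2$. The theorem follows from (8) and (9). ∎

## B Proofs of the main results

### B.1 Proof of Theorem 1

We use the following facts (Föllmer, 1985; Lehec, 2013). Suppose that Brownian motion is reweighted by a bounded density $F(G_1)$.

- It acquires the drift $u_a=\nabla\log\mathbb E[F(G_1)\mid G_a]$.
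- This drift is a martingale for $a<1$ under the new law.
- The relative entropy with respect to a process with bounded adapted drift $\tilde u$ is $\frac12\mathbb E\int\|u_a-\tilde u_a\|^2da$. The same holds on $[s,1]$ conditionally on the past.

The use of this drift to approximate a measure by Gaussian shifts goes back to Eldan (2018).

**Step 0: choosing the constants.** Let $C_0\ge1$ be such that Lemma 1 gives $e^{C_0\Delta n}$ balls of radius $\omega_0/2$. With $c_0$ from Proposition 2, put
$$\theta=2C_0+1,\qquad\iota=\frac{c_0}{30000\,\theta^2},\qquad J=\lceil1/\iota\rceil,\qquad J_1=\lceil9\theta^2/\iota\rceil .$$
Next choose $\eta$ small in terms of these. Put $t_*=\eta\iota^{J_1}/2$ and $\zeta=(5\eta)^{2/5}\le\omega_0/2$. Take $K$ from Proposition 1 for this $\zeta$, and $\delta$ from Proposition 2 for this $t_*$.

Then choose $\varepsilon\le\min(\delta,\eta)$ small in terms of everything so far, and put $\beta=4\theta\varepsilon$. Finally, choose $c\le\varepsilon$ smaller still.

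Suppose that an algorithm with $k\le cn$ queries achieves $h_G(\hat x)\ge M(G)-\varepsilon/2$ with probability at least $2e^{-cn}$. We may assume $k\ge1$. We derive a contradiction, which proves the theorem after renaming the constants.

Let $\mathbf P$ be the joint law of $\hat x$ and $(G_a)_{1-\eta\le a\le1}$. Let $\mathcal F_a$ be the filtration of this path.

**Step 1: localizing the output.** Let $S^*=S_{5\eta}(G_{1-\eta}/\sqrt{1-\eta})$. By Proposition 1 with $\rho=1$, the following holds except with exponentially small probability:
$$\text{for every }y\in\Sigma,\text{ any }K\text{ points of }\{x\in S^*:|\langle x,y\rangle|\ge\zeta\}\text{ include an adjacent pair.}\tag{10}$$
When (10) fails, redefine $S^*=\emptyset$.

The tensor $G''=2G-G_{1-\eta}$ has i.i.d. entries of variance $1+3\eta$. So $M(G'')\le e_n+3\eta$ except with exponentially small probability. In that case, each $x\in S_\varepsilon(G)$ satisfies
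$$h_{G_{1-\eta}}(x)=2h_G(x)-h_{G''}(x)\ge e_n-5\eta>0 .$$
Together with Lemma 1 and the concentration of $M(G)$, this shows that
$$\mathcal A=\{\hat x\in S_\varepsilon(G)\cap S^*,\ G\text{ is }\varepsilon\text{-regular}\}$$
has $\mathbf P(\mathcal A)\ge e^{-\varepsilon n}$, provided $c$ is small.

**Step 2: a coarse label.** Define the $\mathcal F_{1-\eta}$-measurable weights
$$w(x)=\mathbf P(\mathcal A,\hat x=x\mid\mathcal F_{1-\eta}),\qquad\nu(z)=\frac{w(z)}{\sum_{x\sim z}w(x)},$$
with $\nu(z)=0$ if $w(z)=0$. They satisfy
$$\sum_xw(x)\sum_{z\sim x}\nu(z)=\sum_xw(x),\qquad\nu\{z:|\langle z,y\rangle|\ge\zeta\}\le K\quad(y\in\Sigma).\tag{11}$$

The identity follows by exchanging the sums. The inequality is the Caro–Wei argument. Give each $z$ in the support of $w$ an independent exponential clock of rate $w(z)$. Then $\nu(z)$ is the probability that $z$ rings first among its neighbors. Points with this property are pairwise nonadjacent, so (10) applies.

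By (11), the following is a probability measure on triples $(\text{path},\hat x,z)$:
$$\mathbf Q=\frac{\mathbf 1_{\mathcal A}\,\mathbf 1\{\hat x\sim z\}\,\nu(z)}{\mathbf P(\mathcal A)}\;\mathbf P .$$

**Step 3: comparison with a smooth label.** For $z$ in the support of $\nu$, let
$$F_z(G)=\max\{h_G(x):x\in S^*,\ x\sim z\},$$
and let $y_z(G)$ be a maximizer. Put
$$q(z\mid G)=\frac{\nu(z)e^{\theta nF_z(G)}}{e^{\theta ne_n}+\sum_{z'}\nu(z')e^{\theta nF_{z'}(G)}}.$$
Assign the remaining mass to a dummy label $\dagger$, with the convention $v_{y_\dagger}=0$. Let $\mathbf S=q(z\mid G)\,\mathbf P$.

If $z$ is adjacent to a point of a ball of radius $\omega_0/2$ centered at $y$, then $|\langle z,y\rangle|\ge\zeta$. So Lemma 1 and (11) show that, whenever $G$ is $\Delta$-regular,
$$\nu\{z:F_z(G)\ge e_n-\Delta\}\le Ke^{C_0\Delta n}.\tag{12}$$

On $\mathcal A$, sum (12) over $\Delta=\varepsilon,2\varepsilon,\dots$. This bounds the denominator of $q$ by $(K+1)e^{\theta n(e_n+2\varepsilon)}$. If also $\hat x\sim z$, then $F_z\ge e_n-\varepsilon$. Therefore
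$$\mathbf Q\le e^{\beta n}\,\mathbf S.\tag{13}$$

Call a pair $(G,z)$ *proper* if $z=\dagger$, or if $G$ is $\delta$-regular and $y_z(G)\in S_\delta(G)$. By Lemma 1 and (12),
$$\mathbf S(\text{not proper})\le e^{-c(\delta)n}+K\sum_{j\ge1}e^{(C_0(j+1)-\theta j)\delta n}\le e^{-c'(\delta)n}.\tag{14}$$

Condition on $(G_{1-\eta},z)$. Both $\mathbf Q$ and $\mathbf S$ then reweight the path by a bounded function of its endpoint. Let $u$ and $\tilde u$ be the two drifts. Differentiating $\log q$ gives
$$\tilde u_a=\theta\sqrt n\;\mathbb E_{\mathbf S}\Big[v_{y_z(G)}-\sum_{z'}q(z'\mid G)\,v_{y_{z'}(G)}\ \Big|\ \mathcal F_a,z\Big],\qquad\|\tilde u_a\|\le2\theta\sqrt n.\tag{15}$$
By (13) and the chain rule for relative entropy,
$$\mathbb E_{\mathbf Q}\int_{1-\eta}^1\|u_a-\tilde u_a\|^2da\le2\beta n.\tag{16}$$

**Step 4: a window with nearly constant drift.** Since $\beta$ is small, (16) provides, for $j=0,\dots,J_1$, a deterministic $t_j\in[\eta\iota^j/2,\eta\iota^j]$ with
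$$\mathbb E_{\mathbf Q}\|u_{1-t_j}-\tilde u_{1-t_j}\|^2\le\iota n .$$
The numbers $\mathbb E_{\mathbf Q}\|u_{1-t_j}\|^2$ are nondecreasing in $j$ and at most $9\theta^2n$. So for some $j<J_1$, the increment from $j$ to $j+1$ is at most $\iota n$.

Fix this $j$, and put $t=t_j\in[t_*,\eta]$ and $s=1-t$. Then $t_{j+1}\le2\iota t$. The martingale property gives
$$\mathbb E_{\mathbf Q}\|u_a-u_s\|^2\le\iota n\qquad(s\le a\le1-t_{j+1}).$$

We now sparsify $\tilde u_s$ by Maurey's sampling method. Given $(\mathcal F_s,z)$, and independently of everything else, draw $J$ independent pairs
$$G^{(l)}\sim\mathbf S(G\in\cdot\mid\mathcal F_s,z),\qquad z^{(l)}\sim q(\cdot\mid G^{(l)}).$$
Extend both $\mathbf Q$ and $\mathbf S$ by this kernel; (13) remains true. Put
$$V=\frac1{2J}\sum_{l=1}^J\big(v_{y_z(G^{(l)})}-v_{y_{z^{(l)}}(G^{(l)})}\big),\qquad\hat u=2\theta\sqrt n\,V.$$
By (15), $\hat u$ has conditional mean $\tilde u_s$ and variance at most $4\theta^2\iota n$.

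For $a\le1-t_{j+1}$, these estimates give $\mathbb E_{\mathbf Q}\|u_a-\hat u\|^2\le18\theta^2\iota n$. On the rest of the window, use (16) and $\|\tilde u_a-\hat u\|\le4\theta\sqrt n$. Altogether,
$$\frac12\,\mathbb E_{\mathbf Q}\int_s^1\|u_a-\hat u\|^2da\le41\theta^2\iota tn+2\beta n.$$

Define a third law $\mathbf R$ as follows. The path up to time $s$, the label and the samples are distributed as under $\mathbf Q$. The path then continues with the constant drift $\hat u$. Finally, $\hat x$ is obtained by running the algorithm on $G_1$.

Under $\mathbf S$, too, the output is obtained by running the algorithm. So by (13), the conditional law of $\hat x$ contributes at most $\beta n$ to $\mathrm{KL}(\mathbf Q\|\mathbf R)$. Hence
$$\mathrm{KL}(\mathbf Q\|\mathbf R)\le42\,\theta^2\iota tn\le c_0tn/700.\tag{17}$$

**Step 5: the spike is spread.** Let $L_s$ be the density of $\mathbf Q$ with respect to $\mathbf P$ on $\mathcal F_s$. Define the events
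$$\mathcal G=\{L_s\ge1/10,\ \chi_t\le e^{-2c_0tn}\},\qquad\mathcal P=\{\text{all }(G^{(l)},z)\text{ and }(G^{(l)},z^{(l)})\text{ are proper}\}.$$
We have $\mathbf Q(L_s<1/10)\le1/10$. By (13), (14) and Proposition 2, the event $\mathcal E=\mathcal G\cap\mathcal P\cap\{\hat x\sim z\}$ therefore has $\mathbf Q(\mathcal E)\ge1/2$.

Condition on $\mathcal F_s$, on the event $\mathcal G$. Let the label $\ell$ consist of $z$ and the $2J$ points appearing in $V$. Let
$$\pi=\mathbf Q(\ell\in\cdot\,,\ \mathcal P\mid\mathcal F_s),\qquad E_\ell=\{x:x\sim z\}.$$
We claim that $\pi$ is $(\alpha,\zeta)$-spread with $\alpha=e^{-c_0tn}$.

- *Targets.* An $\varepsilon$-regular tensor is also $\delta$-regular. So by (11),
$$\pi\{z\sim y\}\le10e^{\varepsilon n}\sum_{z\sim y}\nu(z)\,\mathbf P(\mathcal A,\hat x\sim z\mid\mathcal F_s)\le10e^{\varepsilon n}K\chi_t\le\alpha .$$
- *Points of the spike.* Fix $y$. By (10), a maximal nonadjacent subset of $\{x\in S^*:|\langle x,y\rangle|\ge\zeta\}$ has fewer than $K$ elements. Every point of that set is adjacent to one of them. Under $\mathbf S(\cdot\mid\mathcal F_s)$, each $G^{(l)}$ has the law of $G$ given $G_s$. By properness and (13), each probability in the second part of (2) is at most $10e^{\beta n}K\chi_t\le\alpha$.

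**Step 6: the contradiction.** Under $\mathbf R$, the input is
$$G=G_s+\sqrt t\,\big(G'+\lambda\sqrt n\,V\big),\qquad\lambda=2\theta\sqrt t\le1,$$
where $G'$ is standard and independent of the past and of $\ell$. Absorb the phases due to $G_s$ into the unitaries, and $\sqrt t$ into the query tensors. Apply Theorem 2 with $2J$ points and
$$m=\Big\lceil\frac{c_0tn}{10\log(1/t)}\Big\rceil\le\lambda n .$$

The ratio $t/\eta$ is bounded below by a constant chosen before $\eta$. So for small $\eta$, and because $p\ge3$,
$$(C\lambda n/m)^2\le t^{-1.1},\qquad\zeta^p\le(5\eta)^{1.2}\le t^{1.15}.$$
Consequently,
$$t^{-1.1m}\zeta^{pm}\le e^{-c_0tn/200},\qquad t^{-1.1m}\sqrt\alpha\le t^{-1.1}e^{-0.39c_0tn}.$$
For $k\le cn$ with $c$ small, we also have $\binom{pm+10k}{10k}^{2J}\le e^{c_0tn/1000}$. Hence $\mathbf R(\mathcal E)\le e^{-c_0tn/300}$.

The data-processing inequality now gives
$$\mathrm{KL}(\mathbf Q\|\mathbf R)\ge\mathbf Q(\mathcal E)\log\frac1{\mathbf R(\mathcal E)}-\log2\ge\frac{c_0tn}{600}-\log2 .$$
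This contradicts (17). ∎

### B.2 Proof of Corollary 1

By the union bound, $\max_x|H(x)|\le2n$ except with probability $e^{-n}$. Fix such a $G$. Let $F(\vartheta)$, for $\vartheta\in\mathbb R^{2k}$, be the proj of the state (1) with angles $\vartheta$ onto the successful outcomes. It is a finite trigonometric sum with frequencies in $[-2n,2n]^{2k}$.

Fix a Schwartz function $\varphi$ whose Fourier transform equals one on $[-2,2]$. Then
$$F(\vartheta)=\int F(\vartheta')\prod_jn\,\varphi\big(n(\vartheta_j-\vartheta_j')\big)\,d\vartheta'.$$
For $|\vartheta_j|\le n^{10}$, each factor is bounded in modulus by $Cn^{21}$ times the standard Cauchy density at $\vartheta'_j$. Therefore
$$\sup_\vartheta s_G(\vartheta)\le(Cn^{21})^{4k}\,\mathbb E_{\vartheta'}s_G(\vartheta'),$$
where $\vartheta'$ has independent Cauchy coordinates. Average over $G$ and apply Theorem 1 for each $\vartheta'$. The prefactor is absorbed when $k\le cn/\log n$ with $c$ small. ∎

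## C Proofs of the landscape estimates

We repeatedly use Gaussian concentration. If every variable of a finite centered Gaussian process has variance at most $\sigma^2$, then the maximum exceeds its mean by $y$ with probability at most $e^{-y^2/(2\sigma^2)}$. The same bound holds for deviations below the mean.

### C.1 Proof of Lemma 1

The function $G\mapsto\mathbb E_{G'}M(G+\sqrt\Delta\,G')$ is $n^{-1/2}$-Lipschitz, and its mean is $e_n\sqrt{1+\Delta}\le e_n+\Delta$. If $S_\Delta(G)$ is nonempty, this function is at least $e_n-\Delta+\sqrt\Delta\,\mathcal W(S_\Delta(G))$. Hence $\mathcal W(S_\Delta(G))\le3\sqrt\Delta$ except with probability $e^{-\Delta^2n/2}$.

Apply this to each $\Delta=2^j\delta\le1$. Monotonicity, the trivial bound $\mathcal W\le1.2$ and the concentration of $M(G)$ then give regularity.

For the covering bound, note that $\|v_x-v_y\|^2\ge2(1-|\langle x,y\rangle|)=\min_\pm\|x\pm y\|^2$. By Sudakov's inequality, an $r$-separated subset of $S_\Delta$ with $N$ points satisfies $cr\sqrt{(\log N)/n}\le5\sqrt\Delta$. This proves claim 1.

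Claim 2 follows by taking $r=\delta^{1/4}$, because a ball contains at most $2\sum_{j\le r^2n/4}\binom nj$ points. ∎

### C.2 The cost of a magnetization

For $I\subseteq[n]$ with $|I|=sn\ge1$, and for $\sigma\in\{\pm1\}^I$, let
$$\mu_\sigma(x)=n^{-1/2}\sum_{i\in I}\sigma_ix_i\in[-s,s].$$

**Lemma 6.** *Uniformly in $I$, $\sigma$ and $0\le\mu\le s$,*
$$\mathbb E\max\{h_G(x):|\mu_\sigma(x)|\ge\mu\}\le e_n-\frac{c\mu^2}{\sqrt s}+3n^{-1/4}.$$

*Proof.* Call the left side $e_*$. It does not depend on $\sigma$, since the law of $G$ is invariant under sign changes of the coordinates.

Let $G^I$ retain only the entries of $G$ whose first index lies in $I$. For $\tau\in[0,1]$, put $\Phi(G)=\mathbb E_{G'}M(G+\tau G'^I)$. The tensor $G+\tau G'^I$ has the same law as $G+(\sqrt{1+\tau^2}-1)G^I$, and $\mathbb EM(G^I)\le2\sqrt s$. So $\mathbb E\Phi\le e_n+\tau^2\sqrt s$.

By concentration and Fubini's theorem, there is a tensor $G$ with two properties:

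- $\Phi(G)\le e_n+\tau^2\sqrt s+n^{-1/4}$;
- for at least half of all $\sigma$, the set $T=\{x:h_G(x)\ge e_*-n^{-1/4}\}$ contains a point with $|\mu_\sigma(x)|\ge\mu$.

The Gaussian process $Y_x=h_{G'^I}(x)$ satisfies
$$\mathbb E(Y_x-Y_y)^2=\tfrac2n\big(s-\langle x_I,y_I\rangle\langle x,y\rangle^{p-1}\big)\ge\tfrac1n\min_\pm\|x_I\pm y_I\|^2.$$
For uniform $\sigma$, the process $|\mu_\sigma(x)|$ therefore has subgaussian increments with respect to the canonical metric of $Y$. Talagrand's comparison theorem (Vershynin, 2018, Section 8.6) bounds the expected oscillation of such a process over $T$ by $C\,\mathbb E\max_TY$. Thus
$$\mu/2\le C\,\mathbb E\max_TY+n^{-1/2}.$$

On the other hand, $\Phi(G)\ge e_*-n^{-1/4}+\tau\,\mathbb E\max_TY$. Combining these inequalities with $\tau=\mu/(4C\sqrt s)$ proves the lemma. ∎

### C.3 Proof of Proposition 1

Put $\omega_1=\zeta^{1.4}$ and $K_0=\lceil\omega_1^{-3}\rceil$. Let $\omega$ range over the finitely many values $2^j\omega_1<\omega_0$, $j\ge0$.

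**Step 1: a bound on average energies.** Fix $K_0$ of the tensors, relabeled $G^1,\dots,G^{K_0}$. Fix also $\omega$, $I$, $\sigma$ and the values $\mu_\sigma(x^a)$, and let $\mu$ be the average of these values.

Consider tuples with $|\langle x^a,x^b\rangle|\le2\omega$ for $a\ne b$. Since $p\ge3$, the average of the $h_{G^a}(x^a)$ has variance at most
$$(1/K_0+8\omega^3)/n\le9\omega^3/n.$$
Lemma 6 and convexity bound the expected maximum of this average.

There are at most $(2e/s)^{sn}$ pairs $(I,\sigma)$ with $|I|=sn$, and polynomially many other choices. So with probability at least $1-e^{-\kappa n}$, simultaneously for all such tuples and all $s\ge\omega_1^{1.1}$,
$$\frac1{K_0}\sum_ah_{G^a}(x^a)\le e_n-\frac{c\mu^2}{\sqrt s}+6\sqrt{\omega^3s\log(2e/s)}+3n^{-1/4}.\tag{18}$$

**Step 2: extracting a homogeneous tuple.** Suppose that $K$ points as in the proposition have all pairwise overlaps below $\omega_0$ in absolute value. Replacing $z$ by $-z$ if necessary, at least half of them have $\langle x^a,z\rangle\ge\zeta$.

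Color each pair of these according to whether its overlap is below $-\omega_1$, lies in $[-\omega_1,\omega_1]$, or lies in one of the intervals $(\omega,2\omega]$. For $K$ large, Ramsey's theorem gives a monochromatic set of $K_0$ points. The first color is impossible, since the sum of the points would have negative squared norm. Two cases remain.

*Overlaps in $[-\omega_1,\omega_1]$.* Use (18) with $I=[n]$ and $\sigma=\sqrt n\,z$. The average energy is at most $e_n-c\zeta^2+C\zeta^{2.1}+o(1)$. If $\omega_0$ is small, this is less than $e_n-\zeta^{5/2}$, a contradiction.

*Overlaps in $(\omega,2\omega]$.* The barycenter $\bar x$ has $\|\bar x\|^2\ge\omega$. For $a\in[0,1]$, let $s(a)$ be the fraction of coordinates with $\sqrt n\,|\bar x_i|\ge a$. Splitting the integral at $\sqrt{\omega/2}$ gives
$$\omega\le\int_0^12a\,s(a)\,da\le\frac\omega2+\log\frac2\omega\cdot\sup_aa^2s(a).$$
For small $\omega_0$, there is therefore a level $a$ with $a^2s\ge\omega^{1.1}$, where $s=s(a)$.

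Let $I$ be the corresponding set of coordinates, and let $\sigma$ be the signs of $\bar x$ on $I$. Then $\mu\ge as$ and $s\ge\omega^{1.1}$. By (18), the average energy is below $e_n$ by at least
$$\sqrt s\Big(c\,\omega^{1.1}-6\,\omega^{1.5}\sqrt{\log(2e/s)}\Big)-o(1)\ \ge\ \tfrac c3\,\omega^{1.65}\ \ge\ \tfrac c3\,\zeta^{2.31}\ >\ \zeta^{5/2}.$$
This is again a contradiction. ∎

### C.4 Proof of Proposition 2

Take $K$ and $\kappa$ from Proposition 1 with $\zeta=\omega_0$, and let $\delta\le\omega_0^{5/2}$. If $G$ is $\delta$-regular and $S_\delta(G)\neq\emptyset$, let $x(G)$ be a uniform element of $S_\delta(G)$. Otherwise $x(G)$ is undefined and is adjacent to nothing. These choices are made independently for different tensors.

For standard $G,G'$ with correlation $\rho$, define
$$A_\rho=\max_{z\in\Sigma}\mathbb P(x(G)\sim z\mid G'),\qquad\varphi(\rho)=\max\big\{\mathbb P(x(G)\sim x(G')),\ e^{-2\kappa n/K}\big\}.$$

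**Step 1: a doubling inequality.** Given $G'$, draw $K$ independent copies $G^a$ of $G$. Their pairwise correlation is $\rho^2$. Let $b=\mathbb P(x(G^1)\sim x(G^2)\mid G')$, and let $r$ be the conditional probability that the conclusion of Proposition 1 fails.

If all the $x(G^a)$ are adjacent to the maximizing $z$, then either that conclusion fails or some two of them are adjacent. Hence
$$A_\rho^K\le r+\tbinom K2\,b\,A_\rho^{K-2},\qquad\text{so that}\qquad A_\rho\le K\sqrt b+(2r)^{1/K}.$$
Taking expectations, and using $\mathbb P(x(G)\sim x(G'))\le\mathbb EA_\rho$, we obtain
$$\max\{\varphi(\rho),\mathbb EA_\rho\}\le3K\sqrt{\varphi(\rho^2)}.$$
Iteration gives
$$\mathbb EA_\rho\le9K^2\,\varphi\big(\rho^{2^j}\big)^{2^{-j}},\qquad j\ge1.\tag{19}$$

**Step 2: weak correlation.** Sign symmetry gives $\mathbb P(x(G)=x)\le2^{-n}$ for every $x$. Gaussian hypercontractivity states that $\mathbb Ef(G)g(G')\le\|f\|_{1+\rho}\|g\|_{1+\rho}$. It follows that
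$$\mathbb P(x(G)=x,\ x(G')=y)\le4^{-n/(1+\rho)}.$$
By Hoeffding's inequality, at most $2\cdot4^ne^{-\omega_0^2n/2}$ pairs $(x,y)$ are adjacent. For $\rho\le\omega_0^2/8$, we thus have $\varphi(\rho)\le2e^{-cn}$, with $c$ independent of $\delta$.

**Step 3: conclusion.** Let $\rho=\sqrt{1-t}$. There is $j\ge1$ with $\rho^{2^j}\le\omega_0^2/8$ and $2^j\le C/t$. By (19), $\mathbb EA_\rho\le18K^2e^{-6c_0tn}$ for some $c_0\in(0,1)$ that depends only on $p$.

Lemma 1 gives $\chi_t\le e^{\sigma(\delta)n}A_\rho$. Choosing $\delta$ with $\sigma(\delta)\le c_0t_*$ completes the proof. ∎
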